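\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\osc}{osc}

\title[Gradient regularity under a bounded ellipticity ratio]{Local and global $C^{1,\beta}$-regularity for quasilinear equations with bounded ellipticity ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that solutions of $-\dv\A(x,Du)=f$ have H\"older continuous gradient, in every dimension, as soon as $\A(x,\cdot)$ is $\delta$-monotone. For smooth fields this only asks that the ellipticity ratio be bounded. No radial growth function, differentiability or variational structure is assumed. The estimates hold in the interior and up to the boundary, for Dirichlet and for Neumann problems. The gradient remains continuous for Dini coefficients and $f\in L^{n,1}$.
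\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be bounded and open. We study the gradient of scalar solutions of
\begin{equation}\label{eq}
-\dv\A(x,Du)=f\quad\text{in }\Omega .
\end{equation}
Antonini \cite{A} proved interior and boundary $C^{1,\beta}$ estimates for fields of Orlicz type. These are of class $C^1$ in $\xi\neq0$ and satisfy
\begin{equation}\label{orlicz}
\nabla_\xi\A(x,\xi)\eta\cdot\eta\ge\lambda\,a(|\xi|)|\eta|^2,\qquad|\nabla_\xi\A(x,\xi)|\le\Lambda\,a(|\xi|),
\end{equation}
where $-1<i_a\le ta'(t)/a(t)\le s_a<\infty$. Condition \eqref{orlicz} contains two requirements. The ellipticity ratio is bounded, and the size of $\nabla_\xi\A$ is a well-behaved function of $|\xi|$. We show that the second one can be dropped.

Following Kovalev \cite{K}, a map $A:\R^n\to\R^n$ is called \emph{$\delta$-monotone}, with $\delta\in(0,1]$, if
\begin{equation}\label{mon}
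\big(A(\xi)-A(\eta)\big)\cdot(\xi-\eta)\ge\delta\,|A(\xi)-A(\eta)|\,|\xi-\eta|\quad\text{for all }\xi,\eta\in\R^n .
\end{equation}
We assume that, for all $x,y\in\overline\Omega$ and $\xi\in\R^n$,
\begin{equation}\label{ass}
\begin{gathered}
\A(x,\cdot)\text{ is $\delta$-monotone},\quad|\A(x,0)|\le\Lambda,\quad\Lambda^{-1}\le|\A(x,e_1)-\A(x,0)|\le\Lambda,\\
|\A(x,\xi)-\A(y,\xi)|\le\varpi(|x-y|)\big(1+|\A(y,\xi)|\big),
\end{gathered}
\end{equation}
with $\varpi$ nondecreasing. The field determines its own energy space. Fix $x_*\in\overline\Omega$ and set
\[
b(t)=\max_{|\xi|\le t}|\A(x_*,\xi)-\A(x_*,0)|,\qquad B(t)=\int_0^tb(s)\,ds .
\]
Weak solutions are taken in $W^{1,B}=\{u\in W^{1,1}:\int B(|Du|)<\infty\}$, which does not depend on $x_*$.

\begin{theorem}[Interior regularity]\label{thm:int}
Assume \eqref{ass} with $\varpi(t)=\Lambda t^\alpha$, $\alpha\in(0,1]$, and let $f\in L^d_{loc}(\Omega)$, $d>n$. Then every weak solution $u\in W^{1,B}_{loc}(\Omega)$ of \eqref{eq} belongs to $C^{1,\beta}_{loc}(\Omega)$, where $\beta=\beta(n,\delta,\alpha,d)>0$. For $\Omega''\Subset\Omega'\Subset\Omega$, the norm $\|u\|_{C^{1,\beta}(\Omega'')}$ is bounded in terms of $n,\delta,\Lambda,\alpha,d$, $\diam\Omega$, $\dist(\Omega'',\partial\Omega')$, and upper bounds for $\|f\|_{L^d(\Omega')}$ and $\int_{\Omega'}(|u|+B(|Du|))$.
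\end{theorem}

In the next two statements $\mathcal U'\Subset\mathcal U$ are bounded open sets, $\partial\Omega\cap\mathcal U$ is of class $C^{1,\alpha}$, the field $\A$ is as in Theorem \ref{thm:int}, and $f\in L^d(\Omega\cap\mathcal U)$ with $d>n$.

\begin{theorem}[Dirichlet problems]\label{thm:dir}
Let $u\in W^{1,B}(\Omega\cap\mathcal U)$ solve \eqref{eq} in $\Omega\cap\mathcal U$, with $u=g$ on $\partial\Omega\cap\mathcal U$ and $g\in C^{1,\alpha}$. Then $u\in C^{1,\beta}(\overline\Omega\cap\mathcal U')$, where $\beta=\beta(n,\delta,\alpha,d)>0$.
\end{theorem}

\begin{theorem}[Neumann problems]\label{thm:neu}
Let $\psi\in C^{0,\alpha}(\partial\Omega\cap\mathcal U)$, and let $u\in W^{1,B}(\Omega\cap\mathcal U)$ satisfy
\[
\int_\Omega\A(x,Du)\cdot D\varphi\,dx=\int_\Omega f\varphi\,dx+\int_{\partial\Omega}\psi\varphi\,d\mathcal H^{n-1}\quad\text{for all }\varphi\in C_c^\infty(\mathcal U).
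\]
Then $u\in C^{1,\beta}(\overline\Omega\cap\mathcal U')$, where $\beta=\beta(n,\delta,\alpha,d)>0$.
\end{theorem}

In both theorems the norm is bounded as in Theorem \ref{thm:int}, with $\mathcal U',\mathcal U$ in place of $\Omega'',\Omega'$. The bound depends in addition on the $C^{1,\alpha}$ charts of the boundary and on the norm of $g$ or $\psi$. Taking $\mathcal U'\supset\overline\Omega$ gives global regularity. The proof also covers borderline data.

\begin{theorem}[Borderline data]\label{thm:dini}
In Theorems \ref{thm:int}--\ref{thm:neu}, assume only that $\int_0^1\varpi(t)\,dt/t<\infty$ and that $f$ lies in the Lorentz space $L^{n,1}$, keeping the hypotheses on $\partial\Omega$, $g$ and $\psi$. Then $Du$ is continuous in $\Omega$, respectively in $\overline\Omega\cap\mathcal U'$.
\end{theorem}

\subsection*{Key features of the operator}
Integration along segments shows that \eqref{orlicz} implies \eqref{mon} with $\delta=\lambda/\Lambda$, whatever the function $a$. The remaining conditions in \eqref{ass} also follow from the hypotheses of \cite{A}. Thus Theorems \ref{thm:int}--\ref{thm:neu} contain Theorems 1.1--1.3 of \cite{A}, and the exponent no longer depends on $i_a$, $s_a$ or the Lipschitz constant of $\Omega$.

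For a $C^1$ field, \eqref{mon} is equivalent, up to the value of the constant, to the pointwise inequality $\nabla A(\xi)\eta\cdot\eta\ge c|\nabla A(\xi)||\eta|^2$. So \eqref{mon} is uniform ellipticity with nothing added. Strict monotonicity alone is not enough: Mooney \cite{Mo} found a Lipschitz minimizer of a strictly convex functional in $\R^4$ which is not $C^1$. We do not determine the best exponent $\beta$.

\subsection*{Examples of admissible operators}
The $\delta$-monotone maps form a convex cone that is invariant under translations of $\xi$. It contains every locally uniformly convergent series
\[
A(\xi)=\sum_jc_j|\xi-z_j|^{p_j-2}(\xi-z_j),\qquad c_j>0,\quad1<p_-\le p_j\le p_+<\infty .
\]
If the points $z_j$ are dense and $p_j<2$, this field is not Lipschitz on any open set, whereas \eqref{orlicz} allows one exceptional point. Multiplying it by a rotation close to the identity gives non-variational examples.

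The class also contains $\nabla F$ for every \emph{quasiuniformly convex} $F$ \cite{KMa,K}. This means that $F\in C^1\cap W^{2,1}_{loc}$ is convex, not affine, and $\lambda_{\max}(\nabla^2F)\le C\lambda_{\min}(\nabla^2F)$ a.e. Hence local minimizers of $\int F(Du)$ are of class $C^{1,\beta}$ for all such $F$.

\subsection*{Overview of the literature}
For $p$-Laplace type equations, interior $C^{1,\beta}$ regularity goes back to \cite{U,DB,T}, and boundary regularity to \cite{L88}. Orlicz growth is treated in \cite{L91,A}, with recent extensions in \cite{Mi,O}. Borderline gradient estimates are found in \cite{KM,Ba,LZ}. All these works control the operator by a function of $|\xi|$.

Under \eqref{mon} alone, $C^{1,\beta}$ regularity for $\dv A(Du)=0$ is known in the plane, by quasiregular mapping methods \cite[Theorem 16.4.5]{AIM}. See \cite{DS,LT} for more degenerate planar equations. In higher dimensions the closest results concern quasiuniformly convex integrands. Guarnotta and Mosconi \cite{GM} proved Sobolev regularity of $\nabla F(Du)$. Marino and Mosconi \cite{MM} proved that minimizers are locally Lipschitz when $f=0$, and left the case $f\in L^d$, $d>n$, open. To our knowledge, for $n\ge3$ the continuity of $Du$ was unknown even for these minimizers, as was the Lipschitz bound for non-variational fields.

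\subsection*{Main novelties and ideas of the proofs}
The usual alternative, in which $|Du|$ is either small or the equation is nondegenerate, is unavailable, because $A$ may degenerate near every value of $Du$. We never differentiate the equation, and work with the differences $u(x+t\nu)-u(x)$. As in \cite{DS,Mo}, the aim is to shrink the convex hull $K$ of the values of $Du$ when the ball shrinks. There are three steps.

First, a slope attained at a point is almost attained along a long segment nearby (Proposition \ref{prop:ray}). This already gives the Lipschitz bound.

Second, suppose that $Du$ enters a cap of $K$ whose diameter is $\rho$ times its depth. Then the set where $Du$ lies in a comparable cap has measure at least $c\rho^{\gamma/2}$ times the volume of the dual cap, for some $\gamma>0$ (Proposition \ref{prop:one}).

Third, for any probability measure on $K$, most caps have mass at most a constant times the volume of the dual cap (Lemma \ref{lem:caps}). So either some cap is not visited and can be cut off, or $\rho$ is bounded. In the latter case $Du$ is almost constant.

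The proof of Lemma \ref{lem:caps} uses Macbeath regions, in the spirit of \cite{ELR,BL}. The Neumann problem needs further arguments, since only tangential differences respect the boundary condition. The Dirichlet problem is handled with Krylov's estimate, as in \cite{L88,A}. In the final perturbation argument we measure the excess through the stress field, an idea we take from \cite{KM}.

\subsection*{Plan of the paper}
Section \ref{s:prel} collects preliminaries and states the estimate for homogeneous problems. Its proof for regular solutions fills Sections \ref{s:lip}--\ref{s:neu}. Section \ref{s:main} removes the regularity assumption and proves the main theorems. Appendix \ref{s:app} proves Lemma \ref{lem:caps}.

\subsection*{Notation}
We write $x=(x',x_n)$, call $x_n$ the \emph{height} of $x$, and denote by $B'_r$ a ball of $\R^{n-1}$ and by $D'u$ the tangential gradient. A constant is \emph{universal} if it depends only on $n$ and $\delta$. Unless stated otherwise, $c,C>0$ are universal.

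\section{Preliminary results}\label{s:prel}

\subsection{The stress field}
Let $A$ be nonconstant and $\delta$-monotone. By Kovalev's theorem \cite{K}, $A$ is a quasisymmetric homeomorphism of $\R^n$, with a distortion function that depends only on $\delta$. This function can be taken of power type \cite[Theorem 11.3]{He}. Thus there is a universal $q\ge1$ such that
\[
|A(p+\xi)-A(p)|\le C\max\{s^q,s^{1/q}\}\,|A(p+\zeta)-A(p)|,\qquad s=|\xi|/|\zeta| .
\]
Set $\omega(p,t)=\max_{|\xi|\le t}|A(p+\xi)-A(p)|$ and $G(p,t)=t\,\omega(p,t)$. Then
\begin{equation}\label{om}
\begin{gathered}
|A(p+\xi)-A(p)|\le\omega(p,|\xi|)\le C|A(p+\xi)-A(p)|,\\
cs^q\omega(p,t)\le\omega(p,st)\le Cs^{1/q}\omega(p,t)\quad\text{if }0<s\le1,\\
\omega(p,t)\le C\omega(\tilde p,t)\quad\text{if }|p-\tilde p|\le t .
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{omL}
c(s/L)^q\omega(0,L)\le\omega(p,s)\le C\omega(0,L)\quad\text{if }|p|\le L\text{ and }s\le2L .
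\end{equation}
Distinguishing the cases $t\le\e s$ and $t>\e s$, we also get
\begin{equation}\label{young}
\omega(p,s)\,t\le\e\,G(p,s)+\e\,G(p,t/\e).
\end{equation}
By \eqref{om} and \eqref{ass}, the function $B$ satisfies the $\Delta_2$ and $\nabla_2$ conditions, and $1+|\A(x,\xi)|$ is comparable to $1+b(|\xi|)$.

\subsection{Homogeneous problems}
We consider $\dv A(Du)=0$ in three cases. In case (I) we set $\mathbb H=\R^n$ and $\Gamma=\emptyset$. In the other two, $\mathbb H=\{x_n\ge0\}$ and $\Gamma=\{x_n=0\}$, and on $\Gamma$ we impose
\[
\text{(D)}\quad u=0,\qquad\qquad\text{(N)}\quad A^n(Du)=\psi_0\ \text{ for a constant }\psi_0 .
\]
Put $\B_r(z)=B_r(z)\cap\mathbb H$ for $z\in\mathbb H$, and $\B_r=\B_r(0)$. In case (N) let $\Sigma=\{p:A^n(p)=\psi_0\}$. By \eqref{mon} and \eqref{om}, each vertical line meets $\Sigma$, and
\begin{equation}\label{Sigma}
|p-\tilde p|\le\delta^{-1}|p'-\tilde p'|\quad\text{for }p,\tilde p\in\Sigma .
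\end{equation}
A vector $p$ is \emph{admissible} for $\B_r(z)$ if $B_r(z)\cap\Gamma=\emptyset$, or if $p\in\R e_n$ in case (D), or if $p\in\Sigma$ in case (N).

\begin{theorem}\label{thm:hom}
There is a universal $\beta_0>0$ with the following property. Let $u\in W^{1,B}(\B_r(z))$ be a weak solution in one of the three cases, and let $p$ be admissible. Then, for $0<s\le r/2$,
\begin{equation}\label{hom}
\sup_{\B_{r/2}(z)}|Du-p|+\Big(\frac rs\Big)^{\beta_0}\osc_{\B_s(z)}Du\le C\fint_{\B_r(z)}|Du-p|\,dx .
\end{equation}
\end{theorem}

We may rescale $x$, multiply $u$ by a nonzero constant, and subtract from $u$ an affine function (one vanishing on $\Gamma$, in case (D)). The new function solves a problem of the same kind with the same $\delta$, and $\Sigma$ moves together with the values of $Du$.

We call $A$ \emph{regular} if it is smooth, Lipschitz and strongly monotone. Solutions are then smooth in the interior and $C^1$ up to $\Gamma$ (see \cite{L88}, or \cite{A} with $a\equiv1$). \emph{Until the end of Section \ref{s:neu}, $A$ is regular and $u$ is $C^1$ on the closure of the set considered.}

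By \eqref{mon} and \eqref{om}, $u$ solves $a_{ij}(x)D_{ij}u=0$, where $(a_{ij})$ is the symmetric part of $\nabla A(Du)/|\nabla A(Du)|$ and has universal ellipticity constants. In case (N) with $0\in\Sigma$, \eqref{Sigma} gives $D_nu+\mathbf b(x)\cdot D'u=0$ on $\Gamma$, with $|\mathbf b|\le1/\delta$. We use the Harnack inequality for such problems, which requires no continuity of $a_{ij}$ or $\mathbf b$ (see \cite[Corollary 9.25]{GT} and \cite{L87}). In case (I), and in case (N) with $0\in\Sigma$, it gives
\begin{equation}\label{harnack}
\sup_{\B_{r/2}(z)}U\le C\inf_{\B_{r/2}(z)}U\quad\text{if }U=\mathrm{const}\pm u\ge0\text{ in }\B_r(z).
\end{equation}

\begin{lemma}\label{lem:touch}
In case (N), let $Q=\overline{B'_r}\times[0,y]$ with $0<y\le r$, and let $m>0$.

\textup{(a)} If $0\in\Sigma$ and $|u(x)-u(0,x_n)|\le mr$ in $Q$, then $|u(0,y)-u(0)|\le Cmr$.

\textup{(b)} If $y=r$, then $\osc_Qu\ge cr\dist(0,\Sigma)$.
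\end{lemma}

\begin{proof}
(a) Let $w=u+\frac mr(2|x'|^2-C_1x_n^2)-\frac{5m}\delta x_n$, with $C_1$ so large that $a_{ij}D_{ij}w<0$. The minimum of $w$ over $Q$ is not interior. It is not on the lateral side, where $w(x)\ge w(0,x_n)+mr$. It is not on the bottom, where we would have $|D'u|\le4m$ and $D_nu\ge5m/\delta$, against \eqref{Sigma}. So it is on the top, and this gives $u(0,y)\le u(0)+Cmr$. The same argument applies to $-u$.

(b) Take $(0,p_n)\in\Sigma$ and apply (a) to $u-p_nx_n$, with $mr=\osc_Qu$.
\end{proof}

\subsection{Caps of convex sets}
Let $K\subset\R^m$ be compact and convex. For $\nu\in\R^m$ and $T>0$ define
\begin{gather*}
v_\nu(p)=\nu\cdot p-\min_{\tilde p\in K}\nu\cdot\tilde p,\qquad K_\nu(T)=\{p\in K:v_\nu(p)\le T\},\qquad K_\nu=K_\nu(1),\\
\rho_\nu=\max\{1,\diam K_\nu\},\qquad X_\nu=\{\xi\in\overline{B_1}:|\xi\cdot(p-\tilde p)|\le1\text{ for all }p,\tilde p\in K_\nu\}.
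\end{gather*}
We call $X_\nu$ the dual cap. Let $e\in K$ satisfy $v_\nu(e)=0$. For $p\in K$, the point $e+(p-e)/\max\{1,v_\nu(p)\}$ lies in $K_\nu$. Hence
\begin{equation}\label{cap}
|p-e|\le\rho_\nu(1+v_\nu(p)),\qquad|\xi\cdot(p-e)|\le\max\{1,v_\nu(p)\}\quad\text{for }\xi\in X_\nu .
\end{equation}
If $\rho_\nu>1$ and $\vartheta$ is the unit direction of a diameter of $K_\nu$, then $|\xi\cdot\vartheta|\le1/\rho_\nu$ on $X_\nu$.

\begin{lemma}\label{lem:caps}
Let $\mu$ be a probability measure on $K$, let $T\ge1$ and $\tau\in(0,1)$. For all $\nu\in S^{m-1}$ outside a set of relative measure at most $\tau$,
\[
\mu(K_\nu(T))\le C|X_\nu|\quad\text{and}\quad\rho_\nu\le C(1+\diam K)^{1/2},\qquad C=C(m,T,\tau).
\]
\end{lemma}

The mean width $\mathrm w(K)=\fint_{S^{m-1}}\max_Kv_\nu\,d\nu$ is comparable to $\diam K$. Let $\tilde K\subset K$ be compact and convex, and $R=\diam K\ge1$. If $v_\nu\ge1$ on $\tilde K$ for a unit vector $\nu$, then $v_{\tilde\nu}\ge1/2$ on $\tilde K$ whenever $|\tilde\nu-\nu|\le1/(2R)$. Therefore
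\begin{equation}\label{chop}
\mathrm w(\tilde K)\le\big(1-c(m,R)\big)\,\mathrm w(K)\quad\text{if $v_\nu\ge1$ on $\tilde K$, or if }\diam\tilde K\le c(m)R .
\end{equation}

\section{Boundedness of the gradient}\label{s:lip}

In this section we are in case (I) or (N). Fix a unit vector $\nu$, with $\nu_n\ge0$ in case (N), and set
\[
v=\partial_\nu u,\qquad Z_t(x)=u(x+t\nu)-u(x).
\]
Let $\cO=\B_r(x_0)\cap\{x_n\le y\}$, where $y\le\infty$ exceeds the height of $x_0$. We say that $\phi=(\ell-Z_t)_+$, with $\ell\in\R$, is \emph{compatible} with $\cO$ if it vanishes on $\cO\cap\{x_n=y\}$ and, unless $\nu_n=0$, also on $\cO\cap\Gamma$.

The field $A(Du(\cdot+t\nu))-A(Du)$ is divergence free. If $\nu_n=0$, its normal component vanishes on $\Gamma$. Test it with $\eta\phi$, where $\phi$ is compatible and $\eta\ge0$ is Lipschitz and vanishes on $\partial B_r(x_0)$. By \eqref{mon} and \eqref{om} we obtain
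\begin{equation}\label{cacc}
\int_\cO\eta\,G(Du,|D\phi|)\,dx\le C_1\int_\cO\omega(Du,|D\phi|)\,\phi\,|D\eta|\,dx .
\end{equation}

\begin{lemma}\label{lem:decay}
Let $0<h\le r$, $a\ge0$, $|k|\le L$ and $v\ge-L$. For $0\le t\le h$ put $\phi_t=(kt-a-Z_t)_+$. Assume that each $\phi_t$ is compatible with $\cO$, that $\phi_h=0$ in $\cO$, and that
\begin{equation}\label{ends}
|Du(x)|+|Du(x+t\nu)|\le L\quad\text{whenever $x\in\cO$ and }\phi_t(x)>0 .
\end{equation}
Then $\phi_t(x_0)\le CLh\,e^{-cr/h}$ for $0\le t\le h$.
\end{lemma}

\begin{proof}
Let $W=\max_{0\le t\le h}\phi_t$. Then $W\le2Lh$, and $W$ is $L$-Lipschitz on the convex set $\cO$. For fixed $x$, the function $t\mapsto\phi_t(x)$ vanishes at $0$ and at $h$. Where it is positive,
\[
\partial_t\phi_t(x)=k-v(x+t\nu)=\big(k-v(x)\big)+\nu\cdot D\phi_t(x).
\]
The term $k-v(x)$ does not depend on $t$. If it is nonpositive, integrate from $0$ to the maximum point. Otherwise, integrate from the maximum point to $h$. In both cases $W\le\int_0^h|D\phi_t|\,dt$. The values of $t$ with $|D\phi_t|\ge W/2h$ contribute at least $W/2$ to this integral, so
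\begin{equation}\label{jensen}
G\Big(Du,\frac W{2h}\Big)\le\fint_0^hG(Du,|D\phi_t|)\,dt .
\end{equation}

Let $\lambda=1/(8C_1h)$, with $C_1\ge1$ as in \eqref{cacc}. We may assume $\lambda r\ge1$, since otherwise the claim is trivial. Take $\eta=e^{-\lambda|x-x_0|}-e^{-\lambda r}$, so that $|D\eta|=\lambda\eta+\lambda e^{-\lambda r}$. In \eqref{cacc} we treat the term $\lambda\eta$ by \eqref{young} with $\e=1/(2C_1)$, and the other one by \eqref{omL}. This gives
\[
\int_\cO\eta\,G(Du,|D\phi_t|)\,dx\le\int_\cO\eta\,G\Big(Du,\frac W{4h}\Big)dx+Ce^{-\lambda r}r^nL\,\omega(0,L).
\]
Average in $t$, and use \eqref{jensen} and $G(p,s/2)\le G(p,s)/2$. We get
\[
\int_\cO\eta\,G\Big(Du,\frac W{2h}\Big)dx\le Ce^{-\lambda r}r^nL\,\omega(0,L).
\]
Let $W_0=W(x_0)>0$ and $s=W_0/2L\le h$. On $\cO\cap B_s(x_0)$ we have $W\ge W_0/2$, hence $|Du|\le L$, and also $\eta\ge c$. Since $W=0$ at height $y$, this set contains the upper half of $B_s(x_0)$. By \eqref{omL},
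\[
\Big(\frac{W_0}{Lh}\Big)^{n+q+1}\le C\Big(\frac rh\Big)^ne^{-\lambda r},
\]
and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:ray}
Under the assumptions of Lemma \ref{lem:decay} with $a=0$ and $y=\infty$,
\[
v(x_0)\ge k-CLe^{-cr/h}.
\]
\end{proposition}

\begin{proof}
We may assume $h\le r/4$. Set $h_j=2^{-j}h$ and $r_j=2^{-j/2}r/4$, so that $\sum r_j<r$. Let $k_0=k$ and $k_{j+1}=\max\{-L,\,k_j-CLe^{-cr_j/h_j}\}$. We claim that $Z_{h_j}\ge k_jh_j$ in the ball about $x_0$ of radius $r-\sum_{i<j}r_i$. For $j=0$ this is the hypothesis $\phi_h=0$. The inductive step is Lemma \ref{lem:decay}, applied in balls of radius $r_j$ with $t=h_j/2$. Its hypotheses are inherited because $k_j\le k$. Since $\sum_je^{-cr_j/h_j}\le Ce^{-c'r/h}$, the claim follows on letting $j\to\infty$.
\end{proof}

\begin{proposition}\label{prop:lip}
In case (I), and in case (N) with $0\in\Sigma$,
\begin{equation}\label{lip}
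\sup_{\B_{r/2}(z)}|Du|\le\frac Cr\osc_{\B_r(z)}u .
\end{equation}
\end{proposition}

\begin{proof}
Let $\B_s(x)\subset\B_r(z)$ and $\e>0$. Apply Proposition \ref{prop:ray} to $\pm\nu$, with radius $s/2$, with $h$ a small multiple of $s$, and with $L=2\sup_{\B_s(x)}|Du|$ and $k=-\min\{L,h^{-1}\osc_{\B_s(x)}u\}$. For every $\nu$ (horizontal in case (N)) we find
\begin{equation}\label{eps}
|\partial_\nu u(x)|\le\e\sup_{\B_s(x)}|Du|+\frac{C(\e)}s\osc_{\B_s(x)}u .
\end{equation}
In case (I), choose $s=(r-|x-z|)/2$, multiply by $s$, take the supremum over $x$ and absorb the first term. This proves \eqref{lip}.

In case (N) it suffices to prove \eqref{eps} with $|Du(x)|$ on the left. If $x_n\ge s/8$, this follows from case (I). If $x_n=0$, it follows from \eqref{Sigma}. Otherwise let $Q=\overline{B'_{2x_n}}(x')\times[0,2x_n]\subset\B_{s/2}(x)$. Lemma \ref{lem:touch}(a) gives $\osc_Qu\le Cx_n\sup_Q|D'u|$. Case (I) in $B_{x_n}(x)$ then gives $|Du(x)|\le C\sup_Q|D'u|$, and we apply \eqref{eps} at the points of $Q$.
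\end{proof}

\section{Interior gradient regularity: homogeneous problems}\label{s:int}

The lemmas of this section will also be used at the boundary. So we work in $\B_1$, either in case (I), or in case (N) with $\nu_n=0$ and $0\in\Sigma$. All truncations of $Z_t$ are then compatible with balls. We assume that, for some $\rho\ge1$,
\begin{equation}\label{cone}
v\ge0\quad\text{and}\quad|Du|\le\rho(1+v)\quad\text{in }\B_1 .
\end{equation}
Integration along a segment with endpoints in $\B_1$ shows that
\begin{equation}\label{seg}
u(x+t\nu+\xi)\ge u(x)-t\quad\text{if }|\xi\cdot Du|\le t(1+v)\text{ in }\B_1 .
\end{equation}
This applies in particular when $|\xi|\le t/\rho$.

\begin{lemma}\label{lem:ends}
Let $x\in\B_{3/4}$, $0<t\le1/8$, $k\ge1$ and $Z_t(x)\le kt$. Then $|Du(x)|+|Du(x+t\nu)|\le Ck\rho$.
\end{lemma}

\begin{proof}
By \eqref{seg},
\begin{equation}\label{oneside}
u\le u(x)+2kt\ \text{ in }\B_{t/\rho}(x),\qquad u\ge u(x+t\nu)-2kt\ \text{ in }\B_{t/\rho}(x+t\nu).
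\end{equation}
By \eqref{harnack}, the oscillation of $u$ is at most $Ckt$ in the balls of half the radius. Now use \eqref{lip}.
\end{proof}

Thus a sublevel set of $Z_\ell$ has thickness at least $c\ell/\rho$. The next lemma improves this by a power of $\rho$. Set
\[
\sigma=\frac1{2(q+1)},\qquad\gamma=\sigma^2 .
\]

\begin{lemma}\label{lem:thick}
Let $k\ge1$, $\ell\le1/8$, $x_1\in\B_{1/2}$ and $Z_\ell(x_1)\le k\ell$. Let $\vartheta\perp e_n$ be a unit vector, and put $H=\ell\rho^{\sigma-1}$. Call a height \emph{thick} if some line at that height, parallel to $\vartheta$, meets $\{Z_\ell<(k+1)\ell\}\cap\B_{2\ell}(x_1)$ in a set of length greater than $\ell\rho^{\gamma-1}$.

If $\rho\ge\rho_0(n,\delta,k)$, the thick heights within distance $2H$ of the height of $x_1$ have measure at least $H$.
\end{lemma}

\begin{proof}
Rescale so that $\ell=1$, and write $Z=Z_1$. Constants may depend on $k$. Call the other heights \emph{thin}, and suppose that the claim fails. Then the thin heights have measure greater than $H$ in each of the two intervals of length $2H$ adjacent to the height of $x_1$. Let $s(y)$ be $H^{-1}$ times the measure of the thin heights between $y$ and the height of $x_1$, and let
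\[
\zeta(x)=\max\{|x'-x_1'|,\,s(x_n)\}.
\]
The set $\{\zeta<1\}$ lies in a cylinder of radius $1$ and height $4H$ centred at $x_1$.

Fix $N=\lceil(n+1)/\gamma\rceil+1$. For $1\le j\le N$ let
\[
E_j=\{x\in\mathbb H:\zeta<j/N,\ Z<k+j/N\},\qquad M_j=|E_j|+|E_j^*|/H,
\]
where $E_j^*$ is the part of $E_j$ at thin heights. For $j<N$ take
\[
\eta=\Big(\frac{j+1}N-\zeta\Big)_+,\qquad\phi=\Big(k+\frac{j+1}N-Z\Big)_+ .
\]
Then $\eta\phi\ge N^{-2}$ on $E_j$, and $\eta\phi=0$ outside $E_{j+1}$. Moreover $|D'\eta|\le1$ and $\int_{E_{j+1}}|D\eta|\le M_{j+1}$. On $E_N$ we have $\phi\le k+1$ and, by Lemma \ref{lem:ends}, $|Du|+|DZ|\le C\rho$. Hence \eqref{cacc} and \eqref{omL} give $\int\eta|D\phi|^{q+1}\le C\rho^qM_{j+1}$. By H\"older's inequality,
\[
\int_F\eta|D\phi|\,dx\le C(\rho|F|)^{1-2\sigma}M_{j+1}^{2\sigma}\quad\text{for }F\subset E_{j+1}.
\]

Poincar\'e's inequality on vertical lines now yields
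\[
|E_j|\le CH\int|D(\eta\phi)|\,dx\le CH\rho^{1-2\sigma}M_{j+1}=C\rho^{-\sigma}M_{j+1}.
\]
On each line parallel to $\vartheta$ at a thin height, the set $\{\eta\phi>0\}$ has length at most $\rho^{\gamma-1}$. Since $|E^*_{j+1}|\le HM_{j+1}$ and $\rho H=\rho^\sigma$,
\[
\frac{|E_j^*|}H\le\frac{C\rho^{\gamma-1}}H\int_{E^*_{j+1}}|\partial_\vartheta(\eta\phi)|\,dx\le C\rho^{\gamma}(\rho H)^{-2\sigma}M_{j+1}+C\rho^{\gamma-1}M_{j+1}\le C\rho^{-\gamma}M_{j+1}.
\]
So $M_j\le C\rho^{-\gamma}M_{j+1}$. As $M_N\le C$, we get $M_1\le C\rho^{-n-1}$. But $E_1\supset\B_{c/\rho}(x_1)$, because $|DZ|\le C\rho$ where $Z<k+1$, and $\zeta\le\rho|x-x_1|$. This is a contradiction for large $\rho$.
\end{proof}

\begin{lemma}\label{lem:vol}
In the setting of Lemma \ref{lem:thick}, let $V=\R^n$ in case (I) and $V=\{x_n=0\}$ in case (N), and put $m=\dim V$. Let $X\subset V\cap\overline{B_1}$ be convex and symmetric. Assume that $|\xi\cdot Du|\le1+v$ in $\B_1$ and $|\xi\cdot\vartheta|\le C/\rho$ for all $\xi\in X$. Then, for each thick height $y$,
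\[
\mathcal H^m\big(\{v\le4k+6\}\cap(ye_n+V)\cap\B_{3\ell}(x_1)\big)\ge c\rho^\gamma\ell^m\,\mathcal H^m(X).
\]
\end{lemma}

\begin{proof}
On the line given by Lemma \ref{lem:thick} choose $c\rho^\gamma$ points $x$ with $Z_\ell(x)<(k+1)\ell$, at mutual distance at least $C\ell/\rho$. The sets $x+\frac\ell4\nu+\frac\ell4X$ are disjoint. Let $Y$ be their union. If $z$ belongs to the set associated with $x$, then \eqref{seg} gives
\[
u(z)\ge u(x)-\ell/4,\qquad u(z+\ell\nu/2)\le u(x+\ell\nu)+\ell/4 .
\]
So the mean of $v$ over the segment $[z,z+\ell\nu/2]$ is at most $2k+3$, and $v\le4k+6$ on half of it. By Fubini's theorem, the set in the statement has measure at least $\mathcal H^m(Y)/2$.
\end{proof}

\begin{proposition}\label{prop:one}
Assume \eqref{cone}, and let $v(x_0)\le4$ for some $x_0\in\B_{1/8}$.

\textup{(a)} We have $|Du|\le C(n,\delta,\rho)$ in $\B_{1/2}$.

\textup{(b)} In case (I), let $X$ and a unit vector $\vartheta$ satisfy the hypotheses on $X$ in Lemma \ref{lem:vol}. If $\rho$ exceeds a universal constant, then $|\{v\le26\}\cap B_1|\ge c\rho^{\gamma/2}|X|$.
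\end{proposition}

\begin{proof}
We use Proposition \ref{prop:ray} with $k=5$, $r=1/8$ and $L=C\rho$, as allowed by Lemma \ref{lem:ends}. If $h\le1/8$ and $C\rho e^{-c/h}<1$, it shows that $Z_h(x_1)<5h$ for some $x_1\in\B_{1/4}$.

(a) Fix such an $h=h(\rho)$. By Lemma \ref{lem:ends}, both $|Du|$ and $|DZ_h|$ are at most $C\rho(1+Z_h/h)$ in $\B_{1/2}$. So $\log(1+Z_h/h)$ has Lipschitz constant $C\rho/h$. It is bounded at $x_1$, hence everywhere in $\B_{1/2}$, and so is $Du$.

(b) For large $\rho$ we can take $h=\rho^{-\gamma/(2n)}$. Rotate so that $\vartheta\perp e_n$, and apply Lemmas \ref{lem:thick} and \ref{lem:vol} with $\ell=h$ and $k=5$.
\end{proof}

\begin{proposition}\label{prop:int}
In case (I), $\osc_{B_s}Du\le Cs^{\beta_0}\osc_{B_1}Du$ for $0<s\le1$.
\end{proposition}

\begin{proof}
Let $K=\conv Du(\overline{B_1})$ and $\tilde K=\conv Du(\overline{B_{1/8}})$. By iteration, it suffices to show that $\mathrm w(\tilde K)\le(1-c)\mathrm w(K)$. Normalize $\diam K=R$, a large universal constant to be chosen.

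Let $\mu$ be the image under $Du$ of the normalized Lebesgue measure of $B_1$. Lemma \ref{lem:caps} provides a unit vector $\nu$ with $\mu(K_\nu(26))\le C|X_\nu|$. Subtract $e\cdot x$ from $u$, with $e$ as in \eqref{cap}. Then $v=v_\nu(Du)$, and \eqref{cone} holds with $\rho=\rho_\nu$.

If $v\ge1$ in $B_{1/8}$, we conclude by \eqref{chop}. Otherwise Proposition \ref{prop:one}(b), with $X=X_\nu$, shows that $\rho$ is bounded by a universal constant independent of $R$. Part (a) then gives $\diam\tilde K\le C$, and \eqref{chop} applies if $R$ is large.
\end{proof}

\section{Boundary gradient regularity: homogeneous Dirichlet problems}\label{s:dir}

\begin{proposition}\label{prop:dir}
In case (D), let $M=\sup_{\B_1}|u|$. Then $|Du(0)|\le CM$, and $|Du(x)-Du(0)|\le CM|x|^{\beta_0}$ for $x\in\B_{1/8}$.
\end{proposition}

\begin{proof}
We use Krylov's boundary estimate for solutions of $a_{ij}D_{ij}u=0$ vanishing on $\Gamma$ (see \cite[Theorem 9.31]{GT} and \cite[Section 5]{A}). For $z\in\Gamma\cap B_{1/8}$ and $s\le1/4$ it gives
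\[
\sup_{\B_{1/2}}\frac{|u|}{x_n}\le CM,\qquad\osc_{\B_s(z)}\frac u{x_n}\le CMs^{\beta_0},
\]
after decreasing $\beta_0$ if necessary. So $|Du(0)|\le CM$. Given $x\in\B_{1/8}$, take $z=(x',0)$. Then $|Du(z)-Du(0)|\le CM|x'|^{\beta_0}$, and $|u(y)-Du(z)\cdot y|\le CMx_n^{1+\beta_0}$ for $y\in B_{x_n}(x)$. Estimate \eqref{lip}, applied to this difference, gives $|Du(x)-Du(z)|\le CMx_n^{\beta_0}$.
\end{proof}

\section{Boundary gradient regularity: homogeneous Neumann problems}\label{s:neu}

\begin{proposition}\label{prop:neu}
In case (N), $\osc_{\B_s}Du\le Cs^{\beta_0}\osc_{\B_1}Du$ for $0<s\le1$.
\end{proposition}

Let $K=\conv Du(\overline{\B_1})$. It suffices to find a universal $\theta>0$ such that
\begin{equation}\label{goal}
\mathrm w\big(\conv Du(\overline{\B_\theta})\big)\le(1-c)\,\mathrm w(K).
\end{equation}
Normalize $\diam K=R$, a universal constant that will be fixed in Section \ref{s:near}. Set
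\[
K_\Sigma=\conv\{p\in K:\dist(p,\Sigma)\le1\}.
\]
This set is not empty, since $Du\in\Sigma$ on $\Gamma$. We distinguish two situations.

\subsection{The case $K\subset K_\Sigma+\overline{B_1}$}\label{s:near}
Here we use horizontal directions. The segments given by Proposition \ref{prop:ray} need not lie on $\Gamma$, so we count with a measure that charges all scales and heights. Let $\mu_0$ be the probability measure proportional to
\[
\sum_{i,j\ge1}(ij)^{-2}\mu_{ij},\qquad\mu_{ij}=\text{normalized Lebesgue measure of }B'_{2^{-i}}\times(0,2^{-j}).
\]
Set $\kappa=\gamma/(4n)$, $N=\lceil2/\kappa\rceil$, $k_j=2\cdot4^j$ and $T=4k_N+6$. Apply Lemma \ref{lem:caps} to the projection $K'\subset\R^{n-1}$ of $K$ and to the image of $\mu_0$ under $D'u$. We obtain a horizontal unit vector $\nu$ such that
\begin{equation}\label{count}
\mu_0(\{v_\nu(D'u)\le T\})\le C|X_\nu| .
\end{equation}
Here $v_\nu$, $\rho_\nu$ and $X_\nu\subset\R^{n-1}$ refer to $K'$.

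Take $e\in\Sigma$ with $e'\in K'$ and $v_\nu(e')=0$. By \eqref{Sigma} and \eqref{cap}, the inequality $|p-e|\le C\rho_\nu(1+v_\nu(p'))$ holds for all $p\in K$ with $\dist(p,\Sigma)\le1$. It extends to $K_\Sigma$ by convexity, and then to $K$ with a larger constant $C_0$. After subtracting $e\cdot x$ from $u$, we have $0\in\Sigma$ and $v=v_\nu(D'u)$, and \eqref{cone} holds with $\rho=C_0\rho_\nu\le C_0R$.

Let $\theta=(C_0R)^{-3}$. If $v\ge1$ in $\B_\theta$, then \eqref{goal} follows from \eqref{chop}. So assume that $v(x_0)<1$ for some $x_0\in\B_\theta$. We shall prove that $\rho$ is bounded by a universal constant independent of $R$. Proposition \ref{prop:one}(a) and \eqref{chop} then give \eqref{goal}, for a large choice of $R$.

Suppose that $\rho$ is large. For $0\le j\le N$ put
\[
\lambda=\rho^\kappa,\qquad\ell_j=\lambda^{j-N-3},\qquad r_j=2\lambda\ell_j,\qquad H_j=\ell_j\rho^{\sigma-1}.
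\]
Note that $\ell_0\ge\rho^{-3}\ge\theta$. Let $y_j$ be the least height of a point $x_j\in\overline{\B_{r_j}}$ with $Z_{2\ell_j}(x_j)\le2k_j\ell_j$, and $y_j=\infty$ if there is no such point. Proposition \ref{prop:ray} at $x_0$, with $k=2$, $h=2\ell_0$, $r=\lambda\ell_0$ and $L=C\rho$, shows that $y_0\le r_0$.

\emph{Step 1.} Let $j<N$ and $y_j<\infty$. We claim that $y_{j+1}<\infty$, and that each $y\in(y_j,y_{j+1})$ is the height of a point of $\B_{2r_{j+1}}$ where $Z_{\ell_j}\le k_{j+1}\ell_j$.

Otherwise, take a height $y$ at which the claim fails, or $y=\infty$ if $y_{j+1}=\infty$. We apply Lemma \ref{lem:decay} at $x_j$ with
\[
h=2\ell_{j+1},\qquad r=\lambda\ell_{j+1},\qquad k=k_{j+1},\qquad a=k\ell_j,\qquad L=C\rho .
\]
We have $\cO\subset\B_{r_{j+1}}$, so $\phi_h=0$ in $\cO$ by the definition of $y_{j+1}$. At height $y$, since $v\ge0$, we have $Z_t\ge\lfloor t/\ell_j\rfloor k\ell_j\ge kt-a$. Thus every $\phi_t$ is compatible, and \eqref{ends} holds by Lemma \ref{lem:ends}. The lemma gives $\phi_{2\ell_j}(x_j)\le C\rho\lambda\ell_je^{-c\lambda}<\ell_j$. But $\phi_{2\ell_j}(x_j)\ge k\ell_j-2k_j\ell_j=2k_j\ell_j$, a contradiction.

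\emph{Step 2.} We claim that there are $\ell,y\ge\rho^{-4}$, with $5\lambda^2\ell\le1/2$ and $y\le1/2$, such that
\begin{equation}\label{slab}
\big|\{v\le T\}\cap\big(B'_{5\lambda^2\ell}\times(0,y)\big)\big|\ge c\rho^\gamma y\,\ell^{n-1}|X_\nu| .
\end{equation}
We use Lemmas \ref{lem:thick} and \ref{lem:vol} with $X=X_\nu$ and with $\vartheta$ the direction of a diameter of the cap $K'_\nu$.

Suppose first that $y_{j+1}>2\max\{y_j,H_j\}$ for some $j<N$. Choose at least $y_{j+1}/(8H_j)$ heights in $(y_{j+1}/2,y_{j+1})$, at mutual distance at least $4H_j$. By Step 1, Lemma \ref{lem:thick} applies at each of them with $\ell=\ell_j$. So the thick heights fill at least $1/16$ of $(0,2y_{j+1})$. Integrating the bound of Lemma \ref{lem:vol} over them gives \eqref{slab} with $y=2y_{j+1}$.

In the remaining case $y_N\le2^N\max\{y_0,H_{N-1}\}\le H_N$, because $y_0\le2\lambda\rho^{-2}\ell_N$ and $H_{N-1}=H_N/\lambda$. Apply the two lemmas at $x_N$ with $\ell=2\ell_N$. This gives \eqref{slab} with $y=6H_N$.

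\emph{Step 3.} The box in \eqref{slab} lies in the support of some $\mu_{ij}$ with $i,j\le C\log\rho$, and has comparable volume. Hence
\[
\mu_0(\{v\le T\})\ge c(\log\rho)^{-4}\rho^\gamma\lambda^{-2(n-1)}|X_\nu|\ge c(\log\rho)^{-4}\rho^{\gamma/2}|X_\nu| .
\]
Together with \eqref{count}, this bounds $\rho$.

\subsection{The case $K\not\subset K_\Sigma+\overline{B_1}$}
Now $R$ is fixed. By separation, there is a unit vector $\nu_0$ with $v_{\nu_0}>1$ on $K_\Sigma$. If $|\nu-\nu_0|\le1/(2R)$, then $v_\nu\ge1/2$ on $K_\Sigma$. So the points of $K$ where $v_\nu=0$ lie at distance greater than $1$ from $\Sigma$.

Multiply $u$ by a large universal $M$, to be chosen. No constant below depends on $M$. Let $\mu$ be the image under $Du$ of the normalized Lebesgue measure of $\B_1$. By Lemma \ref{lem:caps} with a small universal $\tau$, we can choose a unit vector $\nu$ as above such that
\begin{equation}\label{far}
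|\nu_n|\ge c_1,\qquad\mu(K_\nu(26))\le C|X_\nu|,\qquad\rho:=\rho_\nu\le C\sqrt M .
\end{equation}
Replacing $(u,\nu)$ by $(-u,-\nu)$ if necessary, we assume $\nu_n\ge c_1$. Subtract $e\cdot x$, with $e$ as in \eqref{cap}. Then the inequalities \eqref{cone} hold, $|Du|\le RM$, and $\dist(0,\Sigma)>M$. By Lemma \ref{lem:touch}(b) and the gradient bound, there is a small universal $s>0$ such that
\begin{equation}\label{steep}
\osc_{Q\cap\{x_n\ge sr\}}u\ge cMr\quad\text{for every }Q=\overline{B'_r}(z')\times[0,r]\subset\B_1 .
\end{equation}

\emph{Step 1.} Let $x\in\B_{1/4}$, $t\le1/8$ and $Z_t(x)<2t$, and put $r=t/(8\rho)$. We claim that $x_n>r$.

Suppose not. By \eqref{oneside}, which uses only \eqref{cone}, the function $U=u(x)+4t-u$ is nonnegative in $\B_{8r}(x)$. Since $v\ge0$, we have $U(x+r\nu)\le4t$, and this point has height between $c_1r$ and $2r$. The interior Harnack inequality along a chain of balls gives $U\le Ct=C\rho r$ on $\overline{B'_r}(x')\times[sr,r]$. For large $M$ this contradicts \eqref{steep} and \eqref{far}.

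Consequently $(2t-Z_t)_+$ vanishes on $\Gamma$. Moreover, the balls of radius $r$ about $x$ and $x+t\nu$ are interior. So \eqref{oneside}, \eqref{harnack} and \eqref{lip} give \eqref{ends} with $L=C\rho$.

\emph{Step 2.} Suppose that $v(x_0)<1$ for some $x_0\in\B_{1/8}$. By Step 1, Proposition \ref{prop:ray} applies with $k=2$, $r=1/8$ and $h=c\rho^{-\gamma/(4n)}$. If $c$ is small, it yields $x\in\B_{1/4}$ with $Z_h(x)<2h$. The second half of the segment $[x,x+h\nu]$ contains a point $x_1$ with $v(x_1)\le4$, and the height of $x_1$ is at least $c_1h/2$.

Apply Proposition \ref{prop:one}(b) in the interior ball $B_{c_1h/2}(x_1)$. For large $\rho$ it gives $\mu(K_\nu(26))\ge c\rho^{\gamma/4}|X_\nu|$. By \eqref{far}, we get $\rho\le C$, and hence $h\ge c$.

Now \eqref{cone} is preserved when $u$ is divided by $k\ge1$. So Proposition \ref{prop:one}(a) shows that, if $v\le k$ at the centre of an interior ball, then $|Du|\le Ck$ in the concentric ball of half the radius. A chain of balls starting at $x_1$ gives $|Du|\le C$ on $\overline{B'_{1/4}}\times[s/4,1/4]$. This contradicts \eqref{steep} for large $M$.

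Thus $v\ge1$ in $\B_{1/8}$. Since $\diam K=RM$ is universal, \eqref{chop} gives \eqref{goal}. Proposition \ref{prop:neu} is proved.\qed

\section{Proofs of the main theorems}\label{s:main}

\subsection{Proof of Theorem \ref{thm:hom}}
We may assume that $p=0$, $A(0)=0$ and $\psi_0=0$.

Let $A$ be regular first. Estimate \eqref{lip} holds in all three cases, by Propositions \ref{prop:lip} and \ref{prop:dir}. We combine it with the interpolation inequality
\[
\osc_{\B_s(x)}u\le\e s\sup_{\B_s(x)}|Du|+C(\e)s\fint_{\B_s(x)}|Du|\,dx .
\]
Absorbing as in Proposition \ref{prop:lip}, now with the weight $s^n$, we bound the first term of \eqref{hom}. The second term is bounded by Propositions \ref{prop:int}, \ref{prop:dir} and \ref{prop:neu}. Here, if $s<z_n<r/8$, one passes from $B_s(z)$ to $B_{z_n}(z)$, and then to the half ball of radius $2z_n$ about $(z',0)$.

For a general $A$ we regularize, using a Yosida approximation as in \cite{GM}. Sums, inverses and mollifications of $\delta$-monotone homeomorphisms are $\delta$-monotone. Hence a mollification of $(A^{-1}+\e I)^{-1}+\e I$ is regular and $\delta$-monotone. These fields converge to $A$ locally uniformly as $\e$ and the mollification radius tend to zero. Indeed, $w=(A^{-1}+\e I)^{-1}(\xi)$ satisfies $w=A(\xi-\e w)$, and $|w|\le|A(\xi)|$ by monotonicity.

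Choose Lipschitz functions $g_j\to u$ in $W^{1,B}(\B_r(z))$, vanishing on $\Gamma$ in case (D). Choose regular fields $A_j\to A$ with $A_j(0)=0$, so close to $A$ that $\int G_j(0,|Dg_j|)$ stays bounded. Let $u_j$ solve the problem for $A_j$, with $u_j=g_j$ on the spherical part of the boundary. Testing with $u_j-g_j$ and using \eqref{young}, we see that $\int G_j(0,|Du_j|)$ is bounded. So $u_j$ is bounded in $W^{1,1+1/q}$.

By \eqref{hom} for $u_j$, a subsequence converges in $C^1_{loc}$, up to $\Gamma$, to a solution of the problem for $A$. The limit lies in $W^{1,B}$ by Fatou's lemma, and has the trace of $u$ on the spherical part of the boundary. By strict monotonicity it equals $u$. Since $Du_j\to Du$ in $L^1$, estimate \eqref{hom} passes to the limit.\qed

\subsection{Proof of Theorems \ref{thm:int}--\ref{thm:dini}}
\emph{Step 1: flattening.} Near a boundary point, rotate so that $\Omega=\{x_n>\phi(x')\}$ with $|D\phi|\le1$. Let $\Phi(x)=(x',x_n-\phi(x'))$ and $P=D\Phi^{\top}$. In the Dirichlet case extend $g$ to a $C^{1,\alpha}$ function and put $\psi=0$. In the Neumann case put $g=0$. Then $(u-g)\circ\Phi^{-1}$ solves \eqref{eq} with the field
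\[
\hat\A(\Phi(x),\xi)=P^{\top}\A\big(x,P\xi+Dg(x)\big)+\psi(x',\phi(x'))\sqrt{1+|D\phi(x')|^2}\;e_n .
\]
On $\Gamma$ it either vanishes or has zero conormal derivative. Since $\|P\|\|P^{-1}\|\le3$, the new field is $\delta/3$-monotone. By \eqref{om} it satisfies \eqref{ass}, with a larger $\Lambda$ and with modulus $C\varpi(Ct)+Ct^{\alpha/q}$.

After rescaling, it is therefore enough to treat \eqref{eq} in $\B_1$, with $u=0$ or $\A^n(x,Du)=0$ on $\Gamma$ when $\Gamma\ne\emptyset$.

\emph{Step 2: comparison.} Fix $z\in\B_{1/2}$, and let $\omega$ and $G$ refer to $A=\A(z,\cdot)$. Fix a universal $s\in(1,n)$ such that $W^{1,1+1/q}$ embeds in $L^{s'}$. We say that $(p,\lambda)$ \emph{controls $u$ at scale $r$} if $p$ is admissible for $\B_r(z)$ and
\[
\fint_{\B_r(z)}G(p,|Du-p|)\,dx\le G(p,\lambda).
\]
This property is preserved when $\lambda$ increases. We claim that there are universal $\theta,\e\in(0,1)$ for which the following holds. Suppose that $(p,\lambda)$ controls $u$ at scale $r$, that $\varpi(r)\le\e$, and that
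\begin{equation}\label{small}
\mathcal D(p,r):=\varpi(r)\big(1+|A(p)|\big)+r\Big(\fint_{\B_r(z)}|f|^s\,dx\Big)^{1/s}\le\e\,\omega(p,\lambda).
\end{equation}
Then some pair $(\tilde p,\tilde\lambda)$ controls $u$ at scale $\theta r$, and
\[
|A(\tilde p)-A(p)|\le C\omega(p,\lambda),\qquad\omega(\tilde p,\tilde\lambda)\le\tfrac12\omega(p,\lambda).
\]

To prove this, subtract $p\cdot x$ from $u$ and $A(p)$ from $\A$, and rescale. We may then assume $p=0$, $A(0)=0$ and $r=\lambda=\omega(0,1)=1$. The hypotheses become
\[
|\A(x,Du)-A(Du)|\le\e(1+|A(Du)|),\qquad\|f\|_{L^s}\le C\e,\qquad\int G(0,|Du|)\,dx\le C .
\]
Let $u_0$ solve the homogeneous problem for $A$ in $\B_1(z)$, with $u_0=u$ on the spherical part of the boundary. It exists by the theory of monotone operators. Put $\xi=Du-Du_0$. Test both equations with $u-u_0$. By \eqref{young} we get $\int G(0,|Du_0|)\le C$, and then, by Sobolev's inequality,
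\[
\int G(Du,|\xi|)\,dx\le C\int\big(A(Du)-A(Du_0)\big)\cdot\xi\,dx\le C\e .
\]
Let $\tau=\e^{1/(q+1)}$. Where $|\xi|\ge\tau(1+|Du|)$, \eqref{om} gives $G(0,|\xi|)\le C\tau^{-q}G(Du,|\xi|)$. Elsewhere $G(0,|\xi|)\le\tau G(0,1+|Du|)$. Hence $\int G(0,|\xi|)\le C\tau$.

Take $\tilde p=Du_0(z',0)$ if $B_\theta(z)$ meets $\Gamma$, and $\tilde p=Du_0(z)$ otherwise. This vector is admissible. By Theorem \ref{thm:hom}, $|\tilde p|\le C$ and $|Du_0-\tilde p|\le\lambda_*:=C\theta^{\beta_0}$ in $\B_\theta(z)$. Fix $\theta$ so small that $\omega(\tilde p,4\lambda_*)\le1/2$. For $t\ge\lambda_*$ we have $G(\tilde p,2t)\le C(\theta)G(0,t)$. Therefore
\[
\fint_{\B_\theta(z)}G(\tilde p,|Du-\tilde p|)\,dx\le G(\tilde p,2\lambda_*)+C(\theta)\tau\le G(\tilde p,4\lambda_*)
\]
if $\e$ is small, because $G(\tilde p,2\lambda_*)\ge c\lambda_*^{q+1}$. The claim follows with $\tilde\lambda=4\lambda_*$.

\emph{Step 3: iteration.} From now on constants may depend on all the data, but not on $z$. Let $r_j=\theta^jr_0$. If $f^*$ is the decreasing rearrangement of $f$, the second term of $\mathcal D(p,r_j)$ is at most
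\[
F_j=Cr_j^{1-n/s}\sum_{i\ge j}r_i^{n/s}f^*(|B_{r_{i+1}}|).
\]
Since $s<n$, we have $\sum_jF_j\le C\|f\|_{L^{n,1}}$. If $f\in L^d$, H\"older's inequality allows us to take $F_j=Cr_j^{1-n/d}$ instead.

Choose $r_0$ so that $\sum_j\varpi(r_j)$ is less than a small universal constant. Start with $p_0=0$, or with $p_0=A^{-1}(0)$ in the Neumann case. For a large $\lambda_0$, the pair $(p_0,\lambda_0)$ controls $u$ at scale $r_0$ and satisfies \eqref{small}. Apply Step 2 repeatedly, enlarging $\tilde\lambda$ each time. We obtain pairs $(p_j,\lambda_j)$ controlling $u$ at scale $r_j$, such that the numbers $\omega_j=\omega(p_j,\lambda_j)$ satisfy
\[
\omega_{j+1}=\tfrac12\omega_j+\e^{-1}\mathcal D(p_{j+1},r_{j+1}),\qquad|A(p_{j+1})-A(p_j)|\le C\omega_j ,
\]
with a universal $C$. Sum over $j$, and absorb the terms $\varpi(r_j)\sum_{i<j}\omega_i$. This gives $\sum_j\omega_j\le C$. So $p_j$ and $\lambda_j$ are bounded, and
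\[
\omega_j\le\bar\omega_j:=C2^{-j}+C\sum_{i\le j}2^{i-j}\big(\varpi(r_i)+F_i\big).
\]
Put $t_j=\sum_{i\ge j}\bar\omega_i$. This sequence tends to zero and does not depend on $z$. By \eqref{om}, the vectors $p_j$ converge to a limit $p_\infty(z)$, and $\lambda_j+|p_j-p_\infty(z)|\le Ct_j^{1/q}$. Since $t\le\lambda+G(p,t)/\omega(p,\lambda)$, we conclude that
\[
\fint_{\B_{r_j}(z)}|Du-p_\infty(z)|\,dx\le Ct_j^{1/q}\quad\text{for all }z\in\B_{1/2}\text{ and }j\ge0 .
\]
Thus $Du=p_\infty$ a.e., and $|p_\infty(z)-p_\infty(\tilde z)|\le Ct_j^{1/q}$ whenever $|z-\tilde z|\le r_j/2$. This proves Theorem \ref{thm:dini}.

Under the H\"older assumptions, $t_j\le Cr_j^{\beta_1}$ with $\beta_1=\beta_1(n,\delta,\alpha,d)>0$. So $Du$ is bounded and H\"older continuous with exponent $\beta_1/q$. The bound for $u$ follows from those for $Du$ and $\int|u|$. A covering argument completes the proof of Theorems \ref{thm:int}--\ref{thm:neu}.\qed

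\appendix
\section{Proof of Lemma \ref{lem:caps}}\label{s:app}

Here constants depend only on $m$. We let $\nu$ range over the closed unit ball $\mathbf B$ of $\R^m$, and first take $T=1$. The cap $K_\nu$ depends continuously on $\nu$, so the sets and functions integrated below are measurable. For $p\in K$ define
\[
S_p=\{\nu\in\mathbf B:v_\nu(p)\le1\}=\{\nu\in\mathbf B:p\in K_\nu\}.
\]
The function $\nu\mapsto v_\nu(p)$ is convex and positively $1$-homogeneous. Hence $S_p$ is a convex body, and $tS_p=\{\nu:|\nu|\le t,\ v_\nu(p)\le t\}$.

\emph{Step 1: two inclusions.} Let $\nu\in S_p$, $\xi\in X_\nu$ and $\tilde p\in K$. By \eqref{cap},
\[
(\nu+\xi)\cdot(p-\tilde p)\le1-v_\nu(\tilde p)+1+\max\{1,v_\nu(\tilde p)\}\le3 .
\]
So $\nu+X_\nu\subset3S_p$, and
\begin{equation}\label{A1}
|X_\nu|\le3^m|S_p|\quad\text{for }\nu\in S_p .
\end{equation}

Next suppose that $\nu\pm\xi\in tS_p$, with $t\ge1$. For $\tilde p\in K_\nu$ we have $(\nu\pm\xi)\cdot(p-\tilde p)\le t$ and $\nu\cdot(p-\tilde p)\ge-1$. So $|\xi\cdot(p-\tilde p)|\le2t$, and $\xi\in4tX_\nu$.

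For a convex body $S$ with centroid $o$, and for $0<s\le1$, write $S^s=o+(1-s)(S-o)$. Recall that $o-S\subset m(S-o)$. If $\nu\in S^s$, it follows that $\nu\pm\frac sm(S-o)\subset S$. Therefore
\begin{equation}\label{A2}
\tfrac sm(S-o)\subset4tX_\nu\quad\text{if }S\subset tS_p\text{ and }\nu\in S^s .
\end{equation}

\emph{Step 2: few directions are bad.} Given $N\ge1$, call $\nu\in\mathbf B$ \emph{bad} if $|S_p|>N|X_\nu|$ for some $p\in K_\nu$. For $\zeta\in\mathbf B$ define
\begin{align*}
Y_\zeta&=\{\nu\in\mathbf B\cap(\zeta+16mX_\zeta):v_\nu(\tilde p)\le16m+2\text{ for all }\tilde p\in K_\zeta\},\\
W_\zeta&=\{\nu\in Y_\zeta:N|X_\nu|<(8m)^m|X_\zeta|\}.
\end{align*}
The set $Y=Y_\zeta$ is convex, has measure at most $C|X_\zeta|$, and lies in $(16m+2)S_{\tilde p}$ for any $\tilde p\in K_\zeta$. Suppose that $|Y|>0$. By \eqref{A2}, $|X_\nu|\ge cs^m|Y|$ on $Y^s$. So $W_\zeta$ misses $Y^s$ when $s^m=C|X_\zeta|/(N|Y|)\le1$. Whether or not $s\le1$, we obtain
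\begin{equation}\label{A3}
|W_\zeta|\le ms|Y|\le CN^{-1/m}|X_\zeta| .
\end{equation}

Let $\nu$ be bad, with corresponding point $p$, and let $\zeta\in(S_p)^{1/2}$. By \eqref{A2}, $|S_p|\le(8m)^m|X_\zeta|$ and $\nu-\zeta\in16mX_\zeta$. Since $p\in K_\zeta$, every $\tilde p\in K_\zeta$ satisfies
\[
v_\nu(\tilde p)=v_\nu(p)+\zeta\cdot(\tilde p-p)+(\nu-\zeta)\cdot(\tilde p-p)\le2+16m .
\]
Thus $\nu\in W_\zeta$ for all $\zeta\in(S_p)^{1/2}$, a set of measure $2^{-m}|S_p|$. By \eqref{A1},
\[
\int_{\mathbf B}\frac{\chi_{W_\zeta}(\nu)}{|X_\zeta|}\,d\zeta\ge6^{-m}\quad\text{for every bad }\nu .
\]
Integrating in $\nu$ and using \eqref{A3}, we find that the bad directions lie in a set $\mathcal N$ of measure at most $CN^{-1/m}$.

\emph{Step 3: the mass of the caps.} By Fubini's theorem,
\[
\int_{\mathbf B\setminus\mathcal N}\frac{\mu(K_\nu)}{|X_\nu|}\,d\nu\le N\int_K\int_{S_p}\frac{d\nu}{|S_p|}\,d\mu(p)=N .
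\]
Choose $N$ large and apply Chebyshev's inequality. We get $\mu(K_\nu)\le C(m,\tau)|X_\nu|$ outside a subset of $\mathbf B$ of relative measure $\tau/2$.

For general $T$, apply this to $K/T$. If $0<|\nu|\le1$ and $\hat\nu=\nu/|\nu|$, then $K_{\hat\nu}\subset K_{\hat\nu}(T)\subset K_\nu(T)$. So the dual cap of $K/T$ at $\nu$ lies in $TX_{\hat\nu}$, and the inequality for $K/T$ at $\nu$ implies $\mu(K_{\hat\nu}(T))\le C(m,\tau)T^m|X_{\hat\nu}|$. This proves the first assertion, outside a set of relative measure $\tau/2$.

\emph{Step 4: the diameter of the caps.} Assume $0\in K$. The function $\varphi(\nu)=-\min_K\nu\cdot p$ is convex, with Lipschitz constant at most $\diam K$. For $p,\tilde p\in K_\nu$ and $0<s\le1$,
\[
s|p_i-\tilde p_i|\le\varphi(\nu+se_i)+\varphi(\nu-se_i)-2\varphi(\nu)+2 .
\]
The second difference is nonnegative, and its integral over $[-1,1]^m$ is at most $Cs^2\diam K$. Taking $s=(1+\diam K)^{-1/2}$ gives
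\[
\int_{\mathbf B}\diam K_\nu\,d\nu\le C(1+\diam K)^{1/2}.
\]
Since $K_{\hat\nu}\subset K_\nu$, the second assertion follows from Chebyshev's inequality.\qed

\end{document}
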